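\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}

\begin{document}
\title[Large values of the remainder in the sphere problem]
{Large values of the remainder in the sphere problem and in Weyl's law
on three-dimensional tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the remainder in the sphere problem is not
$O(R(\log R)^C)$ for any $C$. For every rational ellipsoid in $\R^3$ it
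takes values of both signs of size at least
$R\exp((2-\eps)\sqrt{\log R}/\log\log R)$. For the ball, if the sign is
not prescribed, the constant $2$ can be replaced by $2\sqrt2$. The
previous bound, $R\sqrt{\log R}$, goes back to Szeg\H o (1926). The
proof aligns phases, as Jakobson and Polterovich
\cite{JP} do for lengths of geodesics, but for rational frequencies in the
variable $R^2$.
\end{abstract}
\maketitle

\section{Introduction and main results}

\subsection{Lattice points and Weyl's law}
Let $A$ be a positive definite symmetric $3\times3$ matrix, let
$\alpha\in\R^3$, and put $F(v)=(v-\alpha)^TA(v-\alpha)$. The lattice
point remainder of the ellipsoid $\{F\le R^2\}$ is
\begin{equation}\label{defP}
P_F(R)=\#\{v\in\Z^3:\ F(v)\le R^2\}-\frac{4\pi}{3\sqrt{\det A}}\,R^3 .
\end{equation}
For $F(v)=|v|^2$ we omit the subscript; the \emph{sphere problem} asks
for the size of $P(R)$. If $\alpha=0$ and $A/4\pi^2$ is the Gram matrix
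of the lattice dual to $\Gamma$, then $P_F(\lambda)$ is the remainder in
Weyl's law on the flat torus $\R^3/\Gamma$.

We write $f=\Omega(g)$ if $f$ is not $o(g)$, and $f=\Omega_\pm(g)$ if
both $\limsup f/g>0$ and $\liminf f/g<0$. It is expected that
$P(R)=O(R^{1+\eps})$. In the opposite direction, Szeg\H o \cite{Sz}
(negative values) and Tsang \cite{Ts} (positive values) proved that
\begin{equation}\label{szego}
P(R)=\Omega_\pm\bigl(R\sqrt{\log R}\bigr).
\end{equation}
By a theorem of Jarn\'\i k \cite{Ja}, $R\sqrt{\log R}$ is also the order
of the root mean square of $P$. It has remained open whether $|P|$ ever
exceeds its root mean square by an unbounded factor, as happens in the
circle problem; see \cite[Section 2]{IKKN}. In particular, it has not
been known whether $R^\eps$ in the conjectured upper bound can be
replaced by a power of $\log R$. Our first theorem answers both
questions. Put
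\begin{equation}\label{defLambda}
\Lambda(R)=\frac{\sqrt{\log R}}{\log\log R},
\end{equation}
and call $F$ \emph{rational} if $\alpha\in\Q^3$ and $A$ is a real
multiple of a rational matrix.

\begin{theorem}\label{thm:ell}
Let $F$ be rational and let $\eps>0$. For every sufficiently large $R$
there are $r_+,r_-\in[R,2R]$ such that
\begin{equation}\label{bound:ell}
P_F(r_+)\ge R\,e^{(2-\eps)\Lambda(R)},\qquad
P_F(r_-)\le -R\,e^{(2-\eps)\Lambda(R)}.
\end{equation}
In particular, $P_F(R)=\Omega_\pm\bigl(R(\log R)^C\bigr)$ for every $C$.
\end{theorem}

\begin{cor}\label{cor:tori}
The remainder in Weyl's law is
$\Omega_\pm\bigl(\lambda e^{(2-\eps)\Lambda(\lambda)}\bigr)$ for every
$\eps>0$ on each flat three-dimensional torus whose Gram matrix is
proportional to a rational one. The same is true for a residual set of
flat three-dimensional tori.
\end{cor}

The proofs are given in sections \ref{pf:ell} and \ref{pf:tori}.

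\subsection{Estimates for the ball}
For the ball, the class number formula leads to a larger constant.

\begin{theorem}\label{thm:ball}
For every $\eps>0$ and every sufficiently large $R$,
\begin{equation}\label{bound:ball}
\max_{R\le r\le 2R}|P(r)|\ \ge\ R\,e^{(2\sqrt2-\eps)\Lambda(R)}.
\end{equation}
\end{theorem}

Here the proof does not determine the sign of the large value.

\subsection{Mean values of class numbers}
Let $h(-n)$ be the number of classes of primitive positive definite
binary quadratic forms of discriminant $-n$; it is zero for
$n\equiv1,2\pmod4$. The Hurwitz class number is
$H(n)=\sum_{f^2\mid n}h(-n/f^2)$, where the terms $h(-3)$ and $h(-4)$ are
counted with weights $1/3$ and $1/2$. The remainders in Gauss's mean
value formulas are (see \cite{CI2})
\begin{equation}\label{defEH}
\begin{aligned}
E_H(x)&=\sum_{1\le n\le x}H(n)-\frac{\pi}{18}x^{3/2}+\frac x4,\\
E_h(x)&=\sum_{1\le n\le x}h(-n)-\frac{\pi}{18\zeta(3)}x^{3/2}
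+\frac{3x}{2\pi^2}.
\end{aligned}
\end{equation}

\begin{theorem}\label{thm:class}
For every $\eps>0$, both $E_H(x)$ and $E_h(x)$ are
$\Omega\bigl(\sqrt x\,e^{(2-\eps)\Lambda(x)}\bigr)$.
\end{theorem}

Section \ref{sec:proofs} contains the proofs of Theorems \ref{thm:ball}
and \ref{thm:class}.

\subsection{Discussion}\label{discussion}
The upper bound in the sphere problem has been improved many times.
Recent exponents are $29/22$ (Chamizo and Iwaniec \cite{CI1}), $21/16$
(Heath-Brown \cite{HB}) and $55/42$ (Bellotti and Kerr \cite{BK}, who
obtain a further gain from an announced zero-free half-plane for
Dirichlet $L$-functions). For the class number problem see
\cite{CI2}, \cite{JLSX}.

The order of the lower bound, by contrast, has stayed as in \cite{Sz}.
Later work, by Nowak \cite{No}, Adhikari and P\'etermann \cite{AP} and
finally Tsang \cite{Ts}, concerned positive values. In the circle
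problem, Hardy's lower bound was improved by Hafner, Soundararajan
\cite{So} and Lamzouri \cite{La}, among others. As noted in \cite{IKKN},
the ideas of Hafner and Soundararajan give no gain for the sphere, and
the recent treatment by the resonance method in \cite{RSV} again yields
$R\sqrt{\log R}$. For class numbers, the lower bound known to us is
K\"uhleitner's analogue \cite{Ku} of Szeg\H o's estimate.

We share the idea of aligning phases with Jakobson and Polterovich \cite{JP}, who use it for the
local Weyl's law on negatively curved manifolds. They express an average
of the remainder as an oscillating sum over geodesic loops with positive
amplitudes. They align the phases of a growing number of terms by the
Dirichlet box principle, and estimate the total amplitude as a partition
function. The result depends on the cost of the alignment: with the box
principle, a spectral parameter of size $R$ controls about $\log R$
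phases. On the cubic torus the lengths of the loops are the numbers
$\sqrt n$, and the first $\log R$ of them have total amplitude of order
$\sqrt{\log R}$. This is the bound \eqref{szego}.

Our gain comes from aligning another set of frequencies. As
a function of $x=R^2$, the remainder has components with rational
frequencies $a/q$, of amplitude $q^{-1/2}/a$. These are the times at
which the Schr\"odinger flow on the torus, rather than the wave flow,
refocuses. The frequencies whose denominators divide an integer $Q$ have
the common period $Q$, so \emph{all} of them can be aligned at the cost
$Q$. If $Q$ is a product of small primes, it has far more than $\log Q$
divisors, and the partition function
\begin{equation}\label{partition}
\sum_{q\mid Q}q^{-1/2}=\prod_{p\mid Q}\bigl(1+p^{-1/2}\bigr)
=e^{(2+o(1))\Lambda(Q)}
\end{equation}
exceeds every power of $\log Q$. The sign of the quadratic Gauss sum and
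the positivity of $L(1,\chi)$ ensure that the aligned terms do not
cancel. Theorem \ref{thm:ell} uses $Q=R^{1-\eps}$, and Theorem
\ref{thm:ball} uses $Q=R^{2-\eps}$.

Several of our tools are old. Averaging an error term over a progression
with a highly composite modulus is the method of Erd\H os and Shapiro
\cite{ES}. It is closely related to Maier's matrix method \cite{Ma},
\cite{GS2}, and it was applied to lattice points in \cite{AP}, where the
bound obtained in dimension three is $R\log\log R$. Expansions over
rational frequencies are classical for balls of dimension at least four
\cite{Wa}. The use of class numbers in the sphere problem follows
\cite{CI1}. The approximation of $L(1,\chi)$ by short sums through high
moments, used in section \ref{sec:class}, is in the spirit of \cite{El}
and \cite{GS1}.

Our results are consistent with the conjecture $P(R)=O(R^{1+\eps})$.
Remark \ref{limit} shows that $2\sqrt2$ is the limit of the construction.
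We do not know whether it is the true constant.

\section{Averages over arithmetic progressions}

Throughout, $p$ is a prime, $\omega(Q)$ is the number of prime factors of
$Q$, $e(t)=e^{2\pi it}$, and $B(t)=\frac12-\{t\}$. For odd squarefree $q$
we denote by $\chi_q=\leg{\cdot}{q}$ the Jacobi symbol, with
$\chi_1\equiv1$. For $q>1$ it is a primitive real character modulo $q$.
Implied constants may depend on $F$, on the test function $w$ introduced
below, and on the small parameters $\eta$ and $\eps$.

\subsection{Local densities}\label{sec:local}
Let $F$ be rational. Since $P_{cF}(R)=P_F(R/\sqrt c)$, the statement of
Theorem \ref{thm:ell} is unchanged when $F$ is multiplied by a positive
constant. We may therefore assume that $A$ is an integer matrix and that
$F$ is a polynomial with integer coefficients. Multiplying once more by
$\det A$, we may also assume that $\det A$ is a perfect square. Fix an
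even integer $q_0$ divisible by $\det A$ and by the denominators of the
coordinates of $\alpha$.

For $p\nmid q_0$, the congruence $F(v)\equiv l\pmod p$ has
$p^2+p\leg{-l\det A}{p}=p^2+p\leg{-l}{p}$ solutions
\cite[Theorem 6.27]{LN}. Hence, if $Q$ is squarefree and prime to $q_0$,
the congruence $F(v)\equiv l\pmod Q$ has $Q^2\rho_Q(l)$ solutions, where
\begin{equation}\label{defrho}
\rho_Q(l)=\prod_{p\mid Q}\left(1+\frac{\chi_p(-l)}{p}\right)
=\sum_{q\mid Q}\frac{\chi_q(-l)}{q}.
\end{equation}
This function is positive, has mean value $1$, and does not depend on
$F$. We associate with it the $Q$-periodic function
\begin{equation}\label{defD}
D_Q(u)=\sum_{l\bmod Q}\rho_Q(l)\,B\!\left(\frac{u-l}{Q}\right),
\qquad u\in\R .
\end{equation}

\subsection{Smoothed counts}
From now on we use the variable $x=R^2$. Put
$$
N(x)=\#\{v\in\Z^3:F(v)\le x\},\qquad V(x)=\tfrac23\kappa x^{3/2},\qquad
\kappa=\frac{2\pi}{\sqrt{\det A}},
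$$
and let $E(x)=N(x)-V(x)=P_F(\sqrt x)$.

\begin{lemma}\label{poisson}
Let $\eta>0$ and $Q\le X^{1/2-\eta}$. Suppose that $G\in C^\infty(\R)$
vanishes on $[2X,\infty)$ and that $G^{(j)}\ll_j X^{1-j}$ for all
$j\ge0$. Then for every $v_0\in\Z^3$,
$$
\sum_{v\equiv v_0\ (\mathrm{mod}\ Q)}G(F(v))
=Q^{-3}\int_0^\infty G\,dV+O(Q^{-3}).
$$
\end{lemma}

\noindent{\bf Proof.} The function $\Phi=G\circ F$ is supported in a ball
of radius $O(\sqrt X)$, and its derivatives of order $j$ are
$O_j(X^{1-j/2})$. Thus
$\widehat\Phi(\xi)\ll_j X^{5/2}(\sqrt X|\xi|)^{-j}$. By Poisson
summation, our sum equals
$Q^{-3}\sum_{k\in\Z^3}\widehat\Phi(k/Q)e(k\cdot v_0/Q)$. The term $k=0$
is the main term. For $j\ge4$ the others contribute
$O_j(Q^{-3}X^{5/2-j\eta})$, and we take $j$ large. \qed

\subsection{The pretrace formula}
Fix a nonnegative function $w\in C_0^\infty(1,2)$ with integral $1$, and
put $c_w=\kappa\int w(t)\sqrt t\,dt>0$. The following formula is loosely
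analogous to the pretrace formula of \cite{JP}.

\begin{prop}\label{pretrace}
Let $\eta>0$, and let $Q\le X^{1/2-\eta}$ be squarefree and prime to
$q_0$. Then, uniformly in $u\in\R$,
\begin{equation}\label{eq:pretrace}
\frac QX\sum_{x\in u+Q\Z}w\!\left(\frac xX\right)E(x)
=c_w\sqrt X\,D_Q(u)+O(\sqrt X).
\end{equation}
\end{prop}

\noindent{\bf Proof.} Suppose that $F(v)\equiv l\pmod Q$, and let
$\theta_l=\{(u-l)/Q\}$. The points of $u+Q\Z$ that are at least $F(v)$
are $F(v)+Q(j+\theta_l)$, $j\ge0$. Hence $v$ contributes $G_l(F(v))$ to
$\sum_x w(x/X)N(x)$, where
$$
G_l(t)=\sum_{j\ge0}w\!\left(\frac{t+Q(j+\theta_l)}{X}\right).
$$
This sum has $O(X/Q)$ nonzero terms, so Lemma \ref{poisson} applies to
$G_l$. Summing over the $Q^3$ classes $v_0$, we find
\begin{equation}\label{step1}
\sum_{x\in u+Q\Z}w\!\left(\frac xX\right)N(x)
=\frac1Q\sum_{l\bmod Q}\rho_Q(l)\int_0^\infty G_l\,dV+O(1).
\end{equation}

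For $\varphi\in C_0^\infty(\R)$ and $0\le\theta<1$, the Euler--Maclaurin
formula gives
\begin{equation}\label{EM}
\sum_{j\ge0}\varphi(j+\theta)=\int_0^\infty\varphi
+\left(\tfrac12-\theta\right)\varphi(0)
+O\left(\int_\R|\varphi''|\right).
\end{equation}
With $\varphi(z)=w((t+Qz)/X)$ this becomes
$$
G_l(t)=\frac1Q\int_t^\infty w\!\left(\frac sX\right)ds
+B\!\left(\frac{u-l}{Q}\right)w\!\left(\frac tX\right)
+O\!\left(\frac QX\right).
$$
Integrate over $[0,2X]$ against $dV=\kappa\sqrt t\,dt$ and substitute
into \eqref{step1}. Since $\rho_Q$ is positive with mean $1$, we obtain
$$
\sum_{x\in u+Q\Z}w\!\left(\frac xX\right)N(x)
=\frac1Q\int w\!\left(\frac sX\right)V(s)\,ds
+\frac{c_wX^{3/2}}{Q}D_Q(u)+O(Q\sqrt X).
$$
Applying \eqref{EM} to $\varphi(z)=w(Qz/X)V(Qz)$, we also have
$$
\sum_{x\in u+Q\Z}w\!\left(\frac xX\right)V(x)
=\frac1Q\int w\!\left(\frac sX\right)V(s)\,ds+O(Q\sqrt X).
$$
Subtract, multiply by $Q/X$, and use $Q^2\le X$. \qed

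\section{Asymptotics of the periodic term}

\subsection{Fourier expansion}
Let $Q$ be odd and squarefree. For $q\mid Q$ put $\phi_q=0$ if
$q\equiv1\pmod 4$, and $\phi_q=\pi/2$ if $q\equiv3\pmod4$. The next lemma
is a superposition of P\'olya's expansions of character sums.

\begin{lemma}\label{fourier}
For every $u\in\R$,
\begin{equation}\label{eq:fourier}
D_Q(u)=\frac1\pi\sum_{q\mid Q}\frac1{\sqrt q}\sum_{a=1}^\infty
\frac{\chi_q(a)}{a}\sin\left(\frac{2\pi au}{q}+\phi_q\right)+J(u),
\end{equation}
where $J(u)=\rho_Q(u)/2$ for $u\in\Z$ and $J(u)=0$ otherwise.
\end{lemma}

\noindent{\bf Proof.} Insert \eqref{defrho} into \eqref{defD} and use the
identity $\sum_{j\bmod k}B(t+j/k)=B(kt)$ with $k=Q/q$. This gives
\begin{equation}\label{defS}
D_Q(u)=\sum_{q\mid Q}\frac{S_q(u)}{q},\qquad
S_q(u)=\sum_{l\bmod q}\chi_q(-l)\,B\!\left(\frac{u-l}{q}\right).
\end{equation}
The symmetric partial sums of $\sum_{a\ne0}e(at)/(2\pi ia)$ converge to
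$B(t)$ for $t\notin\Z$, and to $B(t)-\frac12$ for $t\in\Z$. The extra
halves produce $J(u)$. By Gauss's theorem \cite[Chapters 2 and 9]{Da},
$$
\sum_{l\bmod q}\chi_q(-l)\,e(-al/q)=\chi_q(a)\,e^{i\phi_q}\sqrt q
\qquad(a\in\Z).
$$
The rest of $S_q(u)$ is therefore
$e^{i\phi_q}\sqrt q\sum_{a\ne0}\chi_q(a)e(au/q)/(2\pi ia)$. Combining the
terms $a$ and $-a$ gives a sine series if $\chi_q$ is even, and a cosine
series if $\chi_q$ is odd. This is \eqref{eq:fourier}. \qed

\subsection{Alignment of the phases}
The box principle, applied to the $2^{\omega(Q)}$ numbers $1/q$ as if
they were unrelated, would align the phases in \eqref{eq:fourier} only
along a sequence whose gaps are bounded by a double exponential in
$\omega(Q)$. In fact they are aligned exactly at each multiple of $Q$,
and the sign is reversed half a period later. Define
\begin{equation}\label{defZ}
Z^+(Q)=\frac1\pi\sum_{\substack{q\mid Q\\ q\equiv3\ (4)}}
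\frac{L(1,\chi_q)}{\sqrt q},\qquad
Z(Q)=\frac1\pi\sum_{\substack{q\mid Q\\ q\equiv3\ (8)}}
\frac{L(1,\chi_q)}{\sqrt q}.
\end{equation}
Since $L(1,\chi_q)>0$, we have $Z^+(Q)\ge Z(Q)\ge0$.

\begin{prop}\label{align}
We have $D_Q(0)=Z^+(Q)+\frac12$ and $D_Q(Q/2)=-2Z(Q)$.
\end{prop}

\noindent{\bf Proof.} The first formula is \eqref{eq:fourier} at $u=0$,
because $\rho_Q(0)=1$. At $u=Q/2\notin\Z$, the angle $2\pi au/q$ is an
odd multiple of $\pi a$. The terms with $q\equiv1\pmod4$ thus vanish. For
$q\equiv3\pmod4$ the inner sum is
$$
\sum_{a\ge1}\frac{(-1)^a\chi_q(a)}{a}=(\chi_q(2)-1)L(1,\chi_q).
$$
It remains to note that $\chi_q(2)=-1$ for $q\equiv3\pmod8$ and
$\chi_q(2)=1$ for $q\equiv7\pmod 8$. \qed

\subsection{Sums over divisors}
We need a lower bound for $L(1,\chi)$. Siegel's bound loses too much,
but we can afford to discard one character. The following statement is a
consequence of the Landau--Page theorem; it is also Tatuzawa's theorem
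\cite{Ta} with the exponent $1/\log Q$.

\begin{lemma}\label{page}
There is an absolute constant $c>0$ such that, for every $Q\ge3$, all
real primitive nonprincipal characters $\chi$ of conductor at most $Q$,
with at most one exception, satisfy $L(1,\chi)\ge c/\log Q$.
\end{lemma}

\begin{prop}\label{grow}
Fix an even integer $q_0$, and let $Q_y$ be the product of the primes
$p\le y$ that do not divide $q_0$. Then, as $y\to\infty$,
\begin{equation}\label{eq:grow}
\log Q_y\sim y,\qquad
\log Z(Q_y)\ge(2+o(1))\frac{\sqrt y}{\log y}.
\end{equation}
\end{prop}

\noindent{\bf Proof.} Write $Q=Q_y$ and
$\Pi=\prod_{p\mid Q}(1+p^{-1/2})$. The prime number theorem gives
$\log Q\sim y$ and $\log\Pi\sim2\sqrt y/\log y$.

Fix primes $p_1\equiv3$ and $p_2\equiv5\pmod8$ that do not divide $q_0$.
For large $y$ they divide $Q$. For each divisor $q'$ of $Q/(p_1p_2)$,
exactly one of $q'$, $q'p_1$, $q'p_2$, $q'p_1p_2$ is congruent to $3$
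modulo $8$. Hence
$$
\sum_{\substack{q\mid Q\\ q\equiv3\ (8)}}q^{-1/2}\ \ge\
(p_1p_2)^{-1/2}\prod_{p\mid Q/(p_1p_2)}\bigl(1+p^{-1/2}\bigr)\ \gg\ \Pi .
$$
Omitting the exceptional modulus of Lemma \ref{page} decreases the left
side by at most $1$. Thus $Z(Q)\gg\Pi/\log Q$ for large $y$, which proves
\eqref{eq:grow}. \qed

\begin{remark}\label{limit}
For $q>1$, the function $S_q$ in \eqref{defS} has mean zero, and its
increments are character sums over intervals. The P\'olya--Vinogradov
inequality gives $S_q(u)\ll\sqrt q\log q$, so that
$$
D_Q(u)\ll\log(2Q)\prod_{p\mid Q}\bigl(1+p^{-1/2}\bigr)
$$
for all $u$. The product does not decrease when the prime factors of $Q$
are replaced by the first $\omega(Q)$ primes. Consequently
$|D_Q(u)|\le e^{(2\sqrt2+o(1))\Lambda(R)}$ for all odd squarefree
$Q\le R^2$. No other choice of such a $Q$, or of $u$, would improve the
constant in \eqref{bound:ball}.
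\end{remark}

\subsection{Proof of Theorem \ref{thm:ell}}\label{pf:ell}
Normalize $F$ as in section \ref{sec:local}, and fix $0<\eta<1/4$. Put
$$
X=R^2,\qquad y=\left(\tfrac12-2\eta\right)\log X,\qquad Q=Q_y .
$$
By Proposition \ref{grow}, for large $R$ we have $Q\le X^{1/2-\eta}$ and
\begin{equation}\label{Zlarge}
\log Z(Q)\ge\bigl(2\sqrt{1-4\eta}+o(1)\bigr)\Lambda(R).
\end{equation}
Apply Proposition \ref{pretrace} with $u=0$ and with $u=Q/2$. By
Proposition \ref{align}, the right side of \eqref{eq:pretrace} is at
least $\frac23c_wRZ(Q)$ in the first case, and at most
$-\frac23c_wRZ(Q)$ in the second. The weights $(Q/X)w(x/X)$ on the left
are nonnegative, are supported in $[X,2X]$, and have sum $1+o(1)$. Hence
there are $x_\pm\in[X,2X]$ with
$$
\pm E(x_\pm)\ge\tfrac12c_wR\,Z(Q).
$$
Take $r_\pm=\sqrt{x_\pm}$. If $\eta$ is small enough in terms of $\eps$,
then \eqref{Zlarge} gives \eqref{bound:ell}. The last assertion of the
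theorem follows because $\Lambda(R)/\log\log R\to\infty$. \qed

\subsection{Proof of Corollary \ref{cor:tori}}\label{pf:tori}
The first assertion is Theorem \ref{thm:ell} with $\alpha=0$. For the
second, keep $\alpha=0$. For $j\ge3$, let $U_j^\pm$ be the interior of
the set of positive definite matrices $A$ such that
$$
\pm P_F(r)>r\,e^{(2-1/j)\Lambda(r)}\quad\text{for some }r>j .
$$
If $A$ is rational, Theorem \ref{thm:ell} provides such an $r$. As $P_F$
is continuous from the right, we may increase $r$ slightly so that no
lattice point lies on the surface $F=r^2$. The inequality then persists
under small changes of $A$. Thus each open set $U_j^\pm$ contains all
rational matrices, and so is dense. The intersection of these sets is the
required residual set. \qed

\section{Class numbers in short progressions}\label{sec:class}

\subsection{The class number formula}
Poisson summation restricts the modulus to $Q<\sqrt X$. For the ball we
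shall take $Q=X^{1-\eps}$, so that a progression modulo $Q$ has only
$X^\eps$ terms up to $X$.

If $d$ is an integer congruent to $0$ or $1$ modulo $4$, let
$\psi_d(k)=\leg dk$, $k\ge1$, be the Kronecker symbol. For all other
rational numbers $d$, put $\psi_d\equiv0$. Dirichlet's class number
formula, for discriminants that need not be fundamental, gives
\cite[Section 5.3]{Co}
\begin{equation}\label{defL}
\cL(n):=\frac{\pi H(n)}{\sqrt n}
=\sum_{f\ge1}\frac1f\sum_{k\ge1}\frac{\psi_{-n/f^2}(k)}{k}.
\end{equation}
Let $r_3(n)$ be the number of $v\in\Z^3$ with $|v|^2=n$. Gauss's three
squares theorem (see \cite[Chapter 4]{Gr}) can be written as
$r_3(n)=12H(4n)-24H(n)$, that is,
\begin{equation}\label{gauss}
\frac{r_3(n)}{\sqrt n}=\frac{24}{\pi}\bigl(\cL(4n)-\cL(n)\bigr),
\qquad n\ge1 .
\end{equation}

\begin{prop}\label{short}
For every $\eta\in(0,1)$ there is $\delta\in(0,1/2)$ with the following
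property. Let $Q$ be odd and squarefree, let $M$ and $l$ be integers with
$Q^\eta\le M\le Q$ and $1\le|l|\le\sqrt Q$, and let $\nu\in\{1,4\}$. Then
\begin{equation}\label{eq:short}
\frac1M\sum_{M<m\le2M}\cL\bigl(\nu(Qm+l)\bigr)
=c_\nu\,\rho_Q(l)+O(Q^{-\delta}),
\end{equation}
where $c_1=\pi^2/12$ and $c_4=\pi^2/6$.
\end{prop}

The proof occupies the rest of this section. We keep the hypotheses of
the proposition and write
$$
n_m=Qm+l,\qquad Y=M^{1/8}.
$$
For $M<m\le 2M$ we have $0<n_m\le3QM\le 3Q^2$. We use freely the bound
$C^{\omega(Q)}\ll Q^\eps$ for fixed $C$, and the similar bounds for
divisor functions.

\subsection{Tails of the $L$-series}
\begin{lemma}\label{squares}
For each $m\in(M,2M]$, the number of $m'\in(M,2M]$ such that $n_mn_{m'}$
is a square is at most $W=2^{\omega(Q)}(1+\sqrt{3M})$.
\end{lemma}

\noindent{\bf Proof.} Let $n_*$ be the squarefree part of $n_m$. Then
$n_{m'}=n_*z^2$ with $1\le z\le\sqrt{3QM}$. Put $Q'=Q/\gcd(Q,l)$, so that
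$Q'\ge\sqrt Q$ and $\gcd(Q',l)=1$. The congruence $n_*z^2\equiv l$ has at
most two solutions modulo each prime factor of $Q'$. Hence $z$ lies in at
most $2^{\omega(Q)}$ classes modulo $Q'$, and each class contains at most
$1+\sqrt{3M}$ of the admissible values. \qed

\begin{lemma}\label{tails}
There is $\delta_1=\delta_1(\eta)>0$ such that, uniformly in $f\ge1$,
$$
\frac1M\sum_{M<m\le2M}\left|\sum_{k>Y}\frac{\psi_{-\nu n_m/f^2}(k)}{k}
\right|\ll Q^{-\delta_1}.
$$
\end{lemma}

\noindent{\bf Proof.} Let $\cD$ be the set of those numbers
$-\nu n_m/f^2$ that are integers congruent to $0$ or $1$ modulo $4$. Then
$|\cD|\le M$. For $d\in\cD$, the function $\psi_d$ is a nonprincipal
character modulo $|d|\le12Q^2$. By partial summation, the terms with
$k>Q^3$ contribute $O(1/Q)$.

For $d,d'\in\cD$, the product $\psi_d\psi_{d'}$ is a character modulo
$dd'\le144Q^4$, and it is nonprincipal unless $dd'$ is a square. Let
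$K\ge Q^5$. By Lemma \ref{squares}, for each $d\in\cD$,
$$
\sum_{d'\in\cD}\Bigl|\sum_{k\le K}\psi_d(k)\psi_{d'}(k)\Bigr|
\le WK+144MQ^4\ll WK .
$$
So the Gram matrix of the vectors $(\psi_d(k))_{k\le K}$ has norm
$O(WK)$. It follows that, for arbitrary coefficients $a_k$,
\begin{equation}\label{sieve}
\sum_{d\in\cD}\Bigl|\sum_{k\le K}a_k\psi_d(k)\Bigr|^2
\ll WK\sum_{k\le K}|a_k|^2 .
\end{equation}

Split $(Y,Q^3]$ into $O(\log Q)$ intervals $I\subset(U,2U]$ with
$Y\le U\le Q^3$, and put $T_d=\sum_{k\in I}\psi_d(k)/k$. Let $j$ be the
least integer with $U^j\ge Q^5$. Then $U^j\le Q^8$. Since
$U\ge Q^{\eta/8}$, we also have $j\le j_0=\lceil40/\eta\rceil$. Expanding
the power,
$$
T_d^{\,j}=\sum_{k\le K}a_k\psi_d(k),\qquad K=(2U)^j,\qquad
a_k\ll Q^{\eps}K^{-1},
$$
with coefficients $a_k$ independent of $d$. Now \eqref{sieve} gives
$$
\frac1M\sum_{d\in\cD}|T_d|^{2j}\ll\frac{Q^{2\eps}W}{M}
\ll Q^{3\eps}M^{-1/2}\le Q^{-\eta/4},
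$$
where we have taken $\eps=\eta/12$. By H\"older's inequality,
$M^{-1}\sum_{d\in\cD}|T_d|\ll Q^{-\eta/(8j_0)}$. Summing over the
intervals $I$ proves the lemma with $\delta_1=\eta/(9j_0)$. \qed

\subsection{Local factors}
For fixed $f$ and $k$, the function $m\mapsto\psi_{-\nu n_m/f^2}(k)$ on
$\Z$ has period $4kf^2$. Denote its mean value by $\beta(f,k)$.

\begin{lemma}\label{euler}
We have
\begin{equation}\label{eq:euler}
\sum_{f,k\ge1}\frac{\beta(f,k)}{fk}=c_\nu\,\rho_Q(l),\qquad
\sum_{f,k\ge1}\frac{|\beta(f,k)|}{(fk)^{3/4}}\ll Q^\eps .
\end{equation}
\end{lemma}

\noindent{\bf Proof.} Write $f=\prod p^{i_p}$ and $k=\prod p^{j_p}$.
Dividing by a square prime to $p$ does not change the Legendre symbol
modulo $p$, and dividing by an odd square does not change the class
modulo $8$. Therefore
$\psi_{-n/f^2}(k)=\prod_p\gamma_p(n;i_p,j_p)$, where
$$
\gamma_2(n;i,j)=\psi_{-n/4^i}(2^j),\qquad
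\gamma_p(n;i,j)=\mathbf 1_{p^{2i}\mid n}\,\chi_p(-n/p^{2i})^j
\quad(p>2),
$$
with the convention $0^0=1$. Each $\gamma_p$ depends only on $n$ modulo a
power of $p$. By the Chinese remainder theorem,
$\beta(f,k)=\prod_p\beta_p(i_p,j_p)$, where $\beta_p(i,j)$ is the mean of
$\gamma_p(\nu n_m;i,j)$ over $m$. We compute the Euler factors
$$
\Sigma_p=\sum_{i,j\ge0}\beta_p(i,j)\,p^{-i-j}.
$$

Let $p$ be odd; the factor $\nu$ then plays no role. The mean $\mu_j$ of
$\chi_p^{\,j}$ equals $1$ for $j=0$, equals $0$ for odd $j$, and equals
$1-1/p$ for even $j\ge2$. Thus
$$
\sum_{j\ge0}\mu_jp^{-j}=\frac{1-p^{-3}}{1-p^{-2}} .
$$
There are three cases.
\begin{itemize}
\item If $p\nmid Q$, then $n_m$ is equidistributed modulo every power of
$p$. So $\beta_p(i,j)=p^{-2i}\mu_j$ and $\Sigma_p=(1-p^{-2})^{-1}$.
\item If $p\mid Q$ and $p\nmid l$, then $\beta_p(0,j)=\chi_p(-l)^j$, and
$\beta_p(i,j)=0$ for $i\ge1$. So $\Sigma_p=(1-\chi_p(-l)/p)^{-1}$.
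\item If $p\mid Q$ and $p\mid l$, then $n_m/p$ is equidistributed modulo
every power of $p$. So $\beta_p(0,j)=\mathbf 1_{j=0}$, and
$\beta_p(i,j)=p^{1-2i}\mu_j$ for $i\ge1$. This gives
$\Sigma_p=1+p^{-2}/(1-p^{-2})=(1-p^{-2})^{-1}$.
\end{itemize}
In both of the last two cases, $\Sigma_p=(1+\chi_p(-l)/p)/(1-p^{-2})$.
Hence
$$
\prod_{p>2}\Sigma_p=\frac{\pi^2}{8}\,\rho_Q(l).
$$

Now let $p=2$. The mean $\mu_j'$ of $\psi_d(2^j)$ over $d$ modulo $8$
equals $1/2$ for $j=0$, equals $0$ for odd $j$, and equals $1/4$ for even
$j\ge2$. Thus $\sum_j\mu_j'2^{-j}=7/12$. If $\nu=1$, then
$\beta_2(i,j)=4^{-i}\mu_j'$, and $\Sigma_2=\frac87\cdot\frac7{12}=\frac23$.
If $\nu=4$, then $\beta_2(0,j)=\mathbf 1_{j=0}$ and
$\beta_2(i,j)=4^{1-i}\mu_j'$ for $i\ge1$, so that
$\Sigma_2=1+\frac12\cdot\frac23=\frac43$. These values give
$c_1=\pi^2/12$ and $c_4=\pi^2/6$.

Finally, the same formulas show that the Euler factor of the second sum
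in \eqref{eq:euler} is $1+O(p^{-3/2})$ for $p\nmid2Q$, and $O(1)$ for
$p\mid 2Q$. This proves the second assertion. It also shows that the
first sum converges absolutely, and so equals $\prod_p\Sigma_p$. \qed

\subsection{Proof of Proposition \ref{short}}
Insert \eqref{defL} into the left side of \eqref{eq:short}. Only
$f\le\sqrt{12}\,Q$ can occur. By Lemma \ref{tails}, the terms with $k>Y$
contribute $O(Q^{-\delta_1}\log Q)$. Since $\nu n_m$ has $O(Q^\eps)$
divisors, the terms with $k\le Y$ and $f>Y$ contribute
$O(Q^\eps Y^{-1}\log Q)$.

For $f,k\le Y$, the period $4kf^2$ is at most $4Y^3$. The average of
$\psi_{-\nu n_m/f^2}(k)$ over $M<m\le2M$ is therefore
$\beta(f,k)+O(Y^3/M)$. So the remaining terms contribute
$$
\sum_{f,k\le Y}\frac{\beta(f,k)}{fk}+O\bigl(M^{-5/8}\log^2Q\bigr).
$$
By Lemma \ref{euler}, this sum is $c_\nu\rho_Q(l)+O(Q^\eps Y^{-1/4})$.
Since $Y\ge Q^{\eta/8}$, all the errors are $O(Q^{-\delta})$ for a
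suitable $\delta=\delta(\eta)>0$, once $\eps$ is small. \qed

\section{Proof of the results for the ball and for class numbers}
\label{sec:proofs}

\subsection{A localized test function}
Proposition \ref{short} gives information only about small nonzero $l$.
This suffices, because the peak of $D_Q$ at the origin is much narrower
than any power of $Q$. For an integer $T\ge1$, define an odd function on
$\Z$ by
\begin{equation}\label{defg}
g(l)=-\sgn(l)\max\left(0,1-\frac{|l|}{T}\right).
\end{equation}
It satisfies $g(0)=0$ and $|g|\le 1$, and its total variation is at most
$4$.

\begin{lemma}\label{local}
For odd squarefree $Q\ge3$,
$$
\sum_{l\in\Z}g(l)\rho_Q(l)=2Z^+(Q)
+O\bigl(2^{\omega(Q)}T^{-1/2}\log Q\bigr).
$$
\end{lemma}

\noindent{\bf Proof.} Insert \eqref{defrho}. As $g$ is odd, the divisors
$q\equiv1\pmod4$ contribute nothing. For $q\equiv3\pmod4$,
$$
\sum_lg(l)\chi_q(-l)=2\sum_{l=1}^T\left(1-\frac lT\right)\chi_q(l)
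=\frac2T\sum_{j=0}^{T-1}\sigma_q(j),\qquad
\sigma_q(j)=\sum_{l=1}^j\chi_q(l).
$$
The function $\sigma_q$ has period $q$, and it is $O(\sqrt q\log q)$ by
the P\'olya--Vinogradov inequality. Its mean value is given by
Dirichlet's formula \cite[Chapter 6]{Da}:
$$
-\frac1q\sum_{l=1}^ql\,\chi_q(l)=\frac{\sqrt q}{\pi}L(1,\chi_q).
$$
The average of $\sigma_q$ over $0\le j<T$ differs from this mean by
$$
O\bigl(\min(1,q/T)\sqrt q\log q\bigr)=O\bigl(q\,T^{-1/2}\log Q\bigr).
$$
Divide by $q$ and sum over $q\mid Q$. \qed

\subsection{Proof of Theorem \ref{thm:ball}}\label{pf:ball}
We treat two sequences $b(n)$ together, each with its own constant
$\kappa$ and remainder $E$:
$$
\bigl(b(n),\,\kappa,\,E(x)\bigr)=\bigl(r_3(n),\,2\pi,\,P(\sqrt x)\bigr)
\quad\text{or}\quad\bigl(H(n),\,\pi/12,\,E_H(x)\bigr).
$$
In both cases the definition of the remainder gives
\begin{equation}\label{diff}
\frac{b(n)}{\sqrt n}=\kappa+\frac{E(n)-E(n-1)}{\sqrt n}+O(n^{-1/2}).
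\end{equation}

Fix $0<\eta<1/10$, and let $\delta$ be as in Proposition \ref{short}. For
large $X$ put
$$
y=(1-2\eta)\log X,\qquad Q=\prod_{2<p\le y}p,\qquad
M=\lceil X/Q\rceil,\qquad T=\lfloor Q^{\delta/2}\rfloor .
$$
Then $Q=X^{1-2\eta+o(1)}$, so $Q^\eta\le M\le Q$. By Proposition
\ref{short}, together with \eqref{defL} and \eqref{gauss}, in both cases
$$
\frac1M\sum_{M<m\le2M}\frac{b(Qm+l)}{\sqrt{Qm+l}}
=\kappa\,\rho_Q(l)+O(Q^{-\delta}),\qquad 1\le|l|\le T .
$$
Multiply by $g(l)$ and sum over $l$. By Lemma \ref{local},
\begin{equation}\label{lower}
\frac1M\sum_{M<m\le2M}\ \sum_lg(l)\frac{b(Qm+l)}{\sqrt{Qm+l}}
=2\kappa Z^+(Q)+o(1).
\end{equation}

On the other hand, $\sum_lg(l)=0$. So \eqref{diff} shows that the inner
sum in \eqref{lower} equals
$$
\sum_l\frac{g(l)}{\sqrt{Qm+l}}\bigl(E(Qm+l)-E(Qm+l-1)\bigr)
+O(TX^{-1/2}).
$$
The function $l\mapsto g(l)/\sqrt{Qm+l}$ has total variation
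$O(X^{-1/2})$, and all the arguments of $E$ lie in $[X,4X]$. After
summation by parts, the inner sum is therefore
$$
O\Bigl(1+X^{-1/2}\max_{X\le n\le4X}|E(n)|\Bigr).
$$
Compare this with \eqref{lower}, and apply Proposition \ref{grow} with
$q_0=2$. We obtain
$$
\max_{X\le n\le4X}|E(n)|\gg\sqrt X\,Z(Q)\ge
\sqrt X\,e^{(2\sqrt{1-2\eta}+o(1))\Lambda(X)}.
$$
Since $\eta$ is arbitrary, for every $\eps>0$ and all large $X$ we have
\begin{equation}\label{final}
\max_{X\le n\le4X}|E(n)|\ge\sqrt X\,e^{(2-\eps)\Lambda(X)}.
\end{equation}
For $b=r_3$ and $X=R^2$ this gives \eqref{bound:ball}, because
$\Lambda(R^2)\sim\sqrt2\,\Lambda(R)$. \qed

\subsection{Proof of Theorem \ref{thm:class}}
The assertion about $E_H$ follows from \eqref{final} with $b=H$. For
$E_h$, sum the definition of $H(n)$ over $n\le x$. The special weights of
$h(-3)$ and $h(-4)$ change the sum by $O(\sqrt x)$. The tails
$x^{3/2}\sum_{f>\sqrt x}f^{-3}$ and $x\sum_{f>\sqrt x}f^{-2}$ are also
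$O(\sqrt x)$. Hence \eqref{defEH} gives
$$
E_H(x)=\sum_{f\le\sqrt x}E_h(x/f^2)+O(\sqrt x).
$$
Suppose that $E_h(x)=O\bigl(\sqrt x\,e^{(2-\eps)\Lambda(x)}\bigr)$ as
$x\to\infty$, for some $\eps\in(0,2)$. Since $\Lambda$ is eventually
increasing, it would follow that
$$
E_H(x)=O\bigl(\sqrt x\,(\log x)\,e^{(2-\eps)\Lambda(x)}\bigr).
$$
This contradicts \eqref{final} with $\eps/2$ in place of $\eps$. \qed

\end{document}
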